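\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\partial_t}
\newcommand{\wt}{\widetilde}
\newcommand{\ft}{\widehat}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\nn}[1]{|\!|\!| #1 |\!|\!|}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Normal form reduction for the mean-field limit]
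{Poincar\'e-Dulac normal form reduction for the mean-field limit
of Bose gases with singular interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We apply infinitely many Poincar\'e-Dulac normal form reductions to the
$N$-body Schr\"odinger equation. This yields the mean-field limit with the
optimal rate $1/N$, for all times and all initial data in $L^2$, for pair
interactions of either sign in $L^p(\R^d)+L^\infty(\R^d)$, $p>\frac d2$,
$p\geq1$, and for finite measures on the line and the circle. In particular,
we derive the one-dimensional cubic NLS from the Lieb-Liniger model at the
optimal rate, assuming only finite mass. The same expansion gives a commutator
bound of order $1/N$ and the limit of time-dependent correlations for initial
states which are not condensed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Mean-field Bose gas and the Hartree equation}

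Let $\Omega$ be $\R^d$ or the circle $\T=\R/2\pi\Z$, and let
$\HH=L^2(\Omega)$. We study the dynamics on $\HH^{\otimes N}$, $N\geq2$,
generated by
\begin{equation}\label{HN}
H_N=-\sum_{i=1}^N\Delta_{x_i}+\frac1N\sum_{1\leq i<l\leq N}w(x_i-x_l),
\end{equation}
and its approximation, for large $N$, by the Hartree equation
\begin{equation}\label{Hartree}
\begin{cases}
i\dt\phi=-\Delta\phi+(w*|\phi|^2)\phi,\\
\phi|_{t=0}=\phi_0,\qquad \|\phi_0\|_{L^2}=1.
\end{cases}
\end{equation}
When $d=1$ and $w$ is a multiple of the Dirac mass $\delta_0$, \eqref{HN} is
the Lieb-Liniger model \cite{LL} and \eqref{Hartree} is the cubic nonlinear
Schr\"odinger equation (NLS). Integrability plays no role below.

The rigorous theory of this limit goes back to Hepp \cite{Hepp},
Ginibre-Velo \cite{GV}, and Spohn \cite{Spohn}; see Erd\H{o}s-Yau \cite{EY}
for the Coulomb potential. For all mass-subcritical interactions, both
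dynamics are globally defined on $L^2$. Quantitative comparisons between them,
however, have required a locally square integrable $w$, or else bounds on the
energy and extra regularity of the data. We have two aims.
\begin{itemize}
\item[(a)] We compare \eqref{HN} and \eqref{Hartree} at the optimal rate in
the subcritical range, using no norm of the data other than the mass.
\item[(b)] We identify the limit for initial states which are not close to a
single condensate, again with no assumption on the energy.
\end{itemize}
We first specify the interactions and the states.

\begin{definition}\label{DEF:w}
We call $w=w_1+w_2$, with $w_1$ and $w_2$ real and even, \emph{admissible} in
either of the following cases.
\begin{itemize}
\item[(i)] $\Omega=\R^d$, $w_2\in L^\infty$, and $w_1\in L^p$ with
$1\leq p<\infty$ and $p>\frac d2$. If $d=p=1$, then $w_1$ may be any finite
measure.
\item[(ii)] $\Omega=\T$, $w_2=0$, and $w_1$ is a finite measure. Here we set
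$d=p=1$.
\end{itemize}
We put $\sigma=1-\frac d{2p}\in(0,1)$ and
$\|w\|_*=\|w_1\|_{L^p}+\|w_2\|_{L^\infty}$, where the $L^1$-norm of a measure
is its total variation.
\end{definition}

For admissible $w$, the operator $H_N$ is defined as a form sum with form
domain $H^1(\Omega^N)$. The equation \eqref{Hartree} has a unique global
solution in $C(\R;L^2)\cap L^q_{\rm loc}(\R;L^r)$, where
$(q,r)=(\frac{8p}d,\frac{4p}{2p-1})$ on $\R^d$ and $(q,r)=(4,4)$ on $\T$. See
\cite{Tsu,BO} and Lemma \ref{LEM:approx}.

\begin{definition}
A \emph{state} is a non-negative operator $\Gamma$ on $\HH^{\otimes N}$ with
trace one. It is \emph{symmetric} if it commutes with the permutations of the
particles. We write $\Gamma(t)=e^{-itH_N}\Gamma e^{itH_N}$ and denote by
$\gamma^{(k)}(t)$ the partial trace of $\Gamma(t)$ over the particles
$k+1,\dots,N$.
\end{definition}

Every bosonic wave function defines a symmetric state. For a unit vector
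$u\in\HH$, let $P_u$ be the orthogonal projection onto $u$, and let
$Q_u=1-P_u$. We use $\|\cdot\|_1$ for the trace norm.

\begin{theorem}[Optimal rate]\label{THM:1}
Let $w$ be admissible. There is $K=K(\Omega,p,\|w\|_*)$ such that
\begin{equation}\label{rate}
\big\|\gamma^{(k)}(t)-P_{\phi(t)}^{\otimes k}\big\|_1
\leq 18k^2e^{K|t|}\Big(\big\|\gamma^{(1)}(0)-P_{\phi_0}\big\|_1+\frac1N\Big)
\end{equation}
for every symmetric state $\Gamma$, every unit vector $\phi_0\in L^2(\Omega)$,
every $1\leq k\leq N$, and every $t\in\R$.
\end{theorem}

\begin{corollary}\label{COR:LL}
Let $\Omega=\R$ or $\T$, and let $w=g\delta_0$ with $g\in\R$. For any unit
vector $\phi_0\in L^2(\Omega)$, the Lieb-Liniger evolution of
$\phi_0^{\otimes N}$ satisfies
\[
\big\|\gamma^{(k)}(t)-P_{\phi(t)}^{\otimes k}\big\|_1
\leq \frac{18k^2e^{K|t|}}N,
\]
where $\phi$ solves $i\dt\phi=-\partial_x^2\phi+g|\phi|^2\phi$ with
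$\phi(0)=\phi_0$, and $K$ is independent of $\phi_0$.
\end{corollary}

\begin{remark}
The order $1/N$ cannot be improved, even for smooth $w$ and $\phi_0$. Indeed,
$N\Tr(\gamma^{(1)}(t)Q_{\phi(t)})$ is the expected number of particles outside
the condensate. By \cite{LNS}, its lower limit is at least the number of
particles created by the Bogoliubov evolution, which is positive in general.
Theorem \ref{THM:1} covers $w=g|x|^{-a}$ for all $g\in\R$ and
$0<a<\min(2,d)$. For $d\geq3$, $a=2$, and $g$ sufficiently negative, $H_N$ is
no longer bounded below. We do not treat the critical exponent $p=\frac d2$.
\end{remark}

Let us compare Theorem \ref{THM:1} with earlier results. For product data, the
rate $1/N$ was obtained by Erd\H{o}s-Schlein \cite{ES} for bounded
interactions. For $w^2\lesssim1-\Delta$ and $\phi_0\in H^1(\R^3)$,
Rodnianski-Schlein \cite{RS} proved the rate $N^{-1/2}$, and Chen-Lee-Schlein
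\cite{CLS} improved it to $1/N$; see also \cite{MPP}. Chen-Lee-Lee \cite{CLL}
extended the latter result to $w\in L^2+L^\infty$. Knowles-Pickl \cite{KP}
went beyond locally square integrable interactions, at slower rates and under
hypotheses on the energy and on the regularity of $\phi$. (Their class also
contains some supercritical interactions, which ours does not.) For data merely
in $L^2$, Fr\"ohlich-Knowles-Schwarz \cite{FKS} treated the Coulomb potential,
with a rate whose exponent deteriorates in time.

In one dimension, Adami-Golse-Teta \cite{AGT} derived NLS from approximate
delta interactions, and Ammari-Breteaux \cite{AB} treated $\delta_0$ itself
for $H^1$-data. Rosenzweig \cite{Ros} obtained an explicit rate, slower than
$1/N$, for $H^2$-data with convergent energy. He also reached solutions of
finite mass, but only from a special class of $N$-body states. To our
knowledge, the rate $1/N$ is new for $w\notin L^2_{\rm loc}$ even when
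$\phi_0$ is smooth, and the convergence in Corollary \ref{COR:LL} is new for
general $\phi_0\in L^2$ even without a rate.

\medskip

We now turn to (b). For a bounded operator $A$ on $\HH$, let $A_i$ be $A$
acting on the $i$th particle, and set
\[
A_i(t)=e^{itH_N}A_ie^{-itH_N},\qquad
\ft A(t)=\frac1N\sum_{i=1}^NA_i(t),\qquad \ft A=\ft A(0).
\]
The next estimate does not involve any state. For bounded interactions, it is
due to Erd\H{o}s-Schlein \cite{ES}.

\begin{theorem}[Commutator bound]\label{THM:2}
Let $w$ and $K$ be as in Theorem \ref{THM:1}. For all bounded operators $A,B$
on $\HH$, all $i\neq l$, and all $t\in\R$, we have
\[
\|[A_i(t),B_l]\|\leq\frac{6e^{K|t|}}N\|A\|\|B\|.
\]
\end{theorem}

\begin{theorem}[General initial states]\label{THM:3}
Let $w$ be admissible, and let $\mu$ be a Borel probability measure on the
unit sphere of $\HH$. Let $\Gamma_N$ be symmetric states such that
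$\gamma_N^{(k)}(0)\to\int P_u^{\otimes k}d\mu(u)$ in trace norm for each $k$.
Denote by $\phi_u$ the solution of \eqref{Hartree} with data $u$. Then, for
all bounded operators $A^1,\dots,A^\nu$ on $\HH$ and all
$t_1,\dots,t_\nu\in\R$,
\begin{equation}\label{corr}
\lim_{N\to\infty}\Tr\big(\Gamma_N\,\ft{A^1}(t_1)\cdots\ft{A^\nu}(t_\nu)\big)
=\int\prod_{s=1}^\nu\av{\phi_u(t_s),A^s\phi_u(t_s)}\,d\mu(u).
\end{equation}
In particular, $\gamma_N^{(k)}(t)\to\int P_{\phi_u(t)}^{\otimes k}d\mu(u)$ in
trace norm for each $k$ and $t$.
\end{theorem}

For singular interactions, Ammari-Nier \cite{AN} propagated such measures
under an assumption of finite kinetic energy. That assumption excludes the
Gibbs measure of the periodic NLS, which gives no mass to $H^{1/2}$. For
grand-canonical Gibbs states, Fr\"ohlich-Knowles-Schlein-Sohinger \cite{FKSS}
proved an analogue of \eqref{corr} for bounded $w$, and along a suitable
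sequence of bounded approximations of $\delta_0$. Theorem \ref{THM:3}, which
concerns a fixed number of particles, allows $\delta_0$ itself and any $\mu$.

\medskip

We work in the interaction representation. Let $H^0=-\sum_i\Delta_{x_i}$. For
a pair $e=\{i,l\}$, set
\[
w_e(t)=e^{itH^0}w(x_i-x_l)e^{-itH^0},\qquad U(t)=e^{itH^0}e^{-itH_N}.
\]
The operator $w_e(t)$ acts only on the particles in $e$. If $w$ is bounded and
$G(t)$ is a strongly $C^1$ family of bounded operators, then
\begin{equation}\label{Heis}
\dt\big(U^*GU\big)=U^*\Big(\dt G+\frac iN\sum_e[w_e(t),G]\Big)U .
\end{equation}

\subsection{Normal form reduction for observables: the formal picture}

Our method comes from the work of Guo-Kwon-Oh \cite{GKO} on unconditional
uniqueness for the periodic cubic NLS; see \cite{Kishi,KOY} for later
developments. There, a term oscillating like $e^{i\omega t}$ is left alone if
$|\omega|$ lies below a threshold, and is differentiated by parts otherwise.
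The procedure is repeated infinitely often. The terms of the $j$th generation
are indexed by ordered trees, whose number grows factorially. The key idea is
to raise the threshold with $j$, so that the denominators outweigh this growth.
The outcome is an equation that can be estimated in $C_tL^2$ alone.

We apply this idea to \eqref{Heis}, starting from a one-particle observable
$G_0=A_1$. In place of a sharp threshold $\lambda$, we use the splitting
\begin{equation}\label{split}
e^{i\omega t}=\lambda\,\frac{e^{i\omega t}}{\lambda-i\omega}
-\dt\bigg(\frac{e^{i\omega t}}{\lambda-i\omega}\bigg),
\qquad
\frac{e^{i\omega t}}{\lambda-i\omega}
=\int_t^\infty e^{-\lambda(s-t)}e^{i\omega s}ds .
\end{equation}
The first term dominates when $|\omega|\ll\lambda$, and the second when
$|\omega|\gg\lambda$. The integral formula makes sense for operators. Given
thresholds $\lambda_1,\lambda_2,\dots$, we therefore define
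\[
G_j(t)=\frac iN\sum_e\int_t^\infty e^{-\lambda_j(s-t)}[w_e(s),G_{j-1}(s)]\,ds,
\]
and formally obtain the normal form equation
\begin{equation}\label{formal}
\dt\sum_{j\geq0}U^*G_jU=\sum_{j\geq1}\lambda_jU^*G_jU .
\end{equation}
There are three obstacles to using \eqref{formal}.
\begin{enumerate}
\item The operator $G_j$ contains $j$ factors of an unbounded interaction, and
no kinetic energy is available to control them.
\item It consists of about $j!$ terms of mean-field size.
\item It involves up to $j+1$ particles, so \eqref{formal} is not a closed
equation for $\gamma^{(1)}$.
\end{enumerate}
For (1), we introduce a norm in which every step gains a negative power of
$\lambda_j$. It is based on Kato smoothing \cite{Kato} for one pair of
particles, a tool first applied to mean-field expansions in \cite{FKS}. For
(2), we take $\lambda_j=2^j\Lambda$, in the spirit of \cite{GKO}. For (3), we
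bound the error in $\gamma^{(k)}$ \emph{linearly} by the error in
$\gamma^{(1)}$, using a symmetrization argument of Pickl \cite{Pickl}; see also
\cite{KP,MPP}. We mention that a resolvent with a large parameter, as in
\eqref{split}, is used in a similar way in the It\^o-Tanaka trick \cite{FGP}.

\medskip

Section \ref{SEC:2} contains the estimate for a single reduction, and Section
\ref{SEC:3} carries out the iteration. In Section \ref{SEC:4}, we prove
Theorems \ref{THM:1} and \ref{THM:2} for bounded $w$, with constants
independent of $\|w\|_{L^\infty}$. In Section \ref{SEC:5}, we pass to singular
interactions and prove Theorem \ref{THM:3}.

\section{Normal form reduction, Part 1: a single step}\label{SEC:2}

Throughout Sections \ref{SEC:2}--\ref{SEC:4}, $w$ is an admissible interaction
which is also a bounded function. Integrals and derivatives of operators are
taken in the strong sense. All families of operators that appear are uniformly
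bounded and strongly continuous, together with their adjoints.

We call such a family $L(t)$, $t\in\R$, \emph{$a$-smooth} if
\begin{equation}\label{smooth}
\int_I\|L(t)\psi\|^2dt\leq a^2|I|^\sigma\|\psi\|^2
\end{equation}
for all $\psi$ and all intervals $I$ with $|I|\leq1$. For $e=\{i,l\}$, let
\[
V_e(t)=|w(x_i-x_l)|^{\frac12}e^{-itH^0}.
\]
Then $w_e(t)=V_e(t)^*S_eV_e(t)$, where $S_e$ is multiplication by the sign of
$w(x_i-x_l)$.

\begin{lemma}\label{LEM:Kato}
The family $V_e$ is $M^{\frac12}$-smooth, where $M=C(\Omega,p)\|w\|_*$.
\end{lemma}

\begin{proof}
The free evolution of the particles outside $e$ is unitary and commutes with
$|w(x_i-x_l)|^{\frac12}$. We may thus assume that $N=2$. The contribution of
$w_2$ to \eqref{smooth} is at most $|I|\|w_2\|_{L^\infty}\|\psi\|^2$, so we
consider only $w_1$.

Let $\Omega=\R^d$. The evolution of the center of mass drops out in the same
way, leaving $e^{2it\Delta}$ in the relative variable. The pair
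$(\frac{4p}d,2p')$ is Schr\"odinger admissible, and $\frac{4p}d>2$. By
H\"older's inequality and the Strichartz estimate \cite{KT},
\[
\int_I\int|w_1|\,|e^{2it\Delta}f|^2dy\,dt
\leq\|w_1\|_{L^p}|I|^\sigma\|e^{2it\Delta}f\|^2_{L^{4p/d}_tL^{2p'}_y}
\lesssim\|w_1\|_{L^p}|I|^\sigma\|f\|_{L^2}^2 .
\]
It remains to integrate over the center of mass.

Let $\Omega=\T$, and let $\psi=\sum\ft\psi(k,l)e^{i(kx_1+lx_2)}$ be a
trigonometric polynomial. For fixed $y$, Plancherel's identity gives
\[
\int_\T\big|(e^{-itH^0}\psi)(x+y,x)\big|^2dx
=2\pi\sum_m\Big|\sum_k\ft\psi(k,m-k)e^{iky}e^{-\frac{it}2(2k-m)^2}\Big|^2 .
\]
After integration against $|w_1(y)|dy$, it suffices to show that
\begin{equation}\label{squares}
\int_I\Big|\sum_{n\in\Z}c_ne^{-\frac{it}2n^2}\Big|^2dt
\lesssim|I|^{\frac12}\sum_n|c_n|^2 .
\end{equation}
Choose $\zeta\geq\mathbf 1_I$ with $\|\zeta\|_{L^1}\lesssim|I|$ and with
Fourier transform supported in $[-|I|^{-1},|I|^{-1}]$. Inserting $\zeta$, we
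bound the left side of \eqref{squares} by $C|I|\sum|c_n||c_{n'}|$, summed over
$|n^2-n'^2|\leq2|I|^{-1}$. For each $n$, there are $O(|I|^{-\frac12})$ such
$n'$. Hence \eqref{squares} follows from Schur's test.
\end{proof}

The next lemma is the main estimate. Its proof uses a dyadic decomposition of
the region $\{t<s\}$, as in Christ-Kiselev \cite{CK}.

\begin{lemma}\label{LEM:ret}
Let $L$, $R$, and $V$ be $a$-, $b$-, and $c$-smooth, respectively. For
$\lambda\geq1$, set
\[
Z(t)=\int_t^\infty e^{-\lambda(s-t)}L(s)^*R(s)\,ds .
\]
Then $\|Z(t)\|\leq4ab\lambda^{-\sigma}$, and $VZ$ is
$C_\sigma abc\,\lambda^{-\frac\sigma2}$-smooth.
\end{lemma}

\begin{proof}
Dividing $\R$ into intervals of length $\lambda^{-1}$, we find that
\begin{equation}\label{weight1}
\int_\R e^{-\lambda|s-m|}\|L(s)\psi\|^2ds\leq4a^2\lambda^{-\sigma}\|\psi\|^2
\end{equation}
for every $m\in\R$. The same holds for $R$, and the bound on $\|Z(t)\|$ follows
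from the Cauchy-Schwarz inequality. Taking the geometric mean of
\eqref{smooth} and \eqref{weight1} and using duality, we also obtain
\begin{equation}\label{weight2}
\Big\|\int_Je^{-\lambda|s-m|}L(s)^*f(s)\,ds\Big\|^2
\leq2a^2\Big(\frac{|J|}\lambda\Big)^{\frac\sigma2}\|f\|_{L^2(J)}^2
\end{equation}
for every interval $J$ with $|J|\leq1$. The analogous bound holds for $V$.

Now fix $I=[t_0,t_1]$ with $|I|\leq1$, and let $f(s)=R(s)\psi$. For $t\in I$,
\[
V(t)Z(t)\psi=e^{-\lambda(t_1-t)}V(t)Z(t_1)\psi
+\int_t^{t_1}e^{-\lambda(s-t)}V(t)L(s)^*f(s)\,ds .
\]
The first term has $L^2(I)$-norm at most
$4abc\lambda^{-\sigma}|I|^{\frac\sigma2}\|\psi\|$. Pairing the second term
with a vector-valued $g\in L^2(I)$ gives
\begin{equation}\label{triangle}
\iint_{t_0<t<s<t_1}e^{-\lambda(s-t)}\av{V(t)^*g(t),L(s)^*f(s)}\,ds\,dt .
\end{equation}
Up to a null set, the domain of integration is the disjoint union of the
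squares $J_-\times J_+$. Here $J$ runs over the dyadic subintervals of $I$, and
$J_-$ and $J_+$ are its left and right halves. If $m$ is the midpoint of $J$,
then
\[
e^{-\lambda(s-t)}=e^{-\lambda|t-m|}e^{-\lambda|s-m|}
\qquad\text{on }J_-\times J_+.
\]
By \eqref{weight2}, this square contributes at most
$2ac(|J|/\lambda)^{\frac\sigma2}\|g\|_{L^2(J)}\|f\|_{L^2(J)}$. We sum over the
$J$ of length $2^{-k}|I|$ by the Cauchy-Schwarz inequality, and then over
$k\geq0$. This bounds \eqref{triangle} by
\[
C_\sigma ac\,\lambda^{-\frac\sigma2}\|g\|_{L^2(I)}\|f\|_{L^2(I)}.
\]
Since $\|f\|_{L^2(I)}\leq b|I|^{\frac\sigma2}\|\psi\|$, the lemma follows.
\end{proof}

For a family $G(t)$ of self-adjoint operators on $\HH^{\otimes N}$, let
$\nn G$ be the least $b\geq0$ such that
\[
\sup_t\|G(t)\|\leq b\qquad\text{and}\qquad
V_eG\text{ is }M^{\frac12}b\text{-smooth for every pair }e.
\]
If $G$ is independent of time, then $\nn G=\|G\|$ by Lemma \ref{LEM:Kato}. One
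step of the reduction is the map
\begin{equation}\label{step}
(\II_{e,\lambda}G)(t)=\int_t^\infty e^{-\lambda(s-t)}\,i[w_e(s),G(s)]\,ds .
\end{equation}
The family $\II_{e,\lambda}G$ is self-adjoint and strongly $C^1$, and
\begin{equation}\label{homol}
\dt\II_{e,\lambda}G=\lambda\,\II_{e,\lambda}G-i[w_e,G].
\end{equation}

\begin{lemma}\label{LEM:step}
There is $C_0=C_0(\sigma)$ such that, for all $N$, $e$, and $\lambda\geq1$,
\[
\nn{\II_{e,\lambda}G}\leq C_0M\lambda^{-\frac\sigma2}\nn G .
\]
\end{lemma}

\begin{proof}
We have
\[
[w_e,G]=V_e^*(S_eV_eG)-(V_eG)^*(S_eV_e).
\]
Both terms have the form $L^*R$, with smoothness constants satisfying
$ab=M\nn G$. Apply Lemma \ref{LEM:ret} with $V=V_{e'}$ and $c=M^{\frac12}$,
for each pair $e'$.
\end{proof}

\section{Normal form reduction, Part 2: all generations}\label{SEC:3}

\subsection{Indexing by ordered graphs}

Fix a self-adjoint operator $A$ on $\HH$ with $\|A\|\leq1$. Let
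$\lambda_j=2^j\Lambda$, where $\Lambda\geq1$ will be chosen in \eqref{choice}.

\begin{definition}
An \emph{ordered graph} of the $j$th generation is a sequence
$\ee=(e_1,\dots,e_j)$ of pairs in $\{1,\dots,N\}$ such that each $e_i$ meets
$\{1\}\cup e_1\cup\dots\cup e_{i-1}$. Its \emph{support} is
$\{1\}\cup e_1\cup\dots\cup e_j$. It is an \emph{ordered tree} if its support
has $j+1$ elements. We denote by $\CC_j$ the set of ordered graphs of the $j$th
generation, and put
\[
G_\ee=\II_{e_j,\lambda_j}\cdots\II_{e_1,\lambda_1}A_1,\qquad
G_j=N^{-j}\sum_{\ee\in\CC_j}G_\ee,\qquad G_0=A_1 .
\]
\end{definition}

The operator $G_\ee(t)$ acts only on the support of $\ee$. Before the $i$th
step, the support has at most $i$ elements, so there are at most $i(N-1)$
choices for $e_i$. Hence
\begin{equation}\label{count}
|\CC_j|\leq j!\,(N-1)^j .
\end{equation}
An ordered tree is specified by distinct labels
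$\ell_1=1,\ell_2,\dots,\ell_{j+1}$ and by integers $1\leq k_i\leq i$, through
$e_i=\{\ell_{k_i},\ell_{i+1}\}$. There are therefore $j!\,N^j\tau_j$ ordered
trees, where
\begin{equation}\label{tau}
\tau_j=\prod_{i=1}^j\Big(1-\frac iN\Big),\qquad 0\leq1-\tau_j\leq\frac{j^2}N .
\end{equation}
Note that $\tau_j=0$ for $j\geq N$. The trees with $\ell_i=i$ define, for every
$j$, an operator on $\HH^{\otimes(j+1)}$ which does not depend on $N$:
\[
T_j=\sum_{k_1=1}^1\cdots\sum_{k_j=1}^j
G_{(\{k_1,2\},\dots,\{k_j,j+1\})},\qquad T_0=A .
\]

\subsection{Example: the first two generations}

In the first generation, $e_1=\{1,l\}$ for some $l\neq1$, and every graph is a
tree. In the second generation, $e_2$ is $\{1,m\}$ or $\{l,m\}$ with a new
label $m$, or else $e_2=e_1$. The first two cases give $2(N-1)(N-2)$ trees,
which correspond to the two terms of $T_2$. The last case gives only $N-1$
graphs, of total weight less than $1/N$ in $G_2$. Such graphs have no
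counterpart for the Hartree equation. They are estimated exactly like trees,
since Lemma \ref{LEM:step} does not depend on the position of the pair $e$.

\subsection{The general generation}

By Lemma \ref{LEM:step}, every $\ee\in\CC_j$ satisfies
\begin{equation}\label{eta}
\sup_t\|G_\ee(t)\|\leq\eta_j
:=\big(C_0M\Lambda^{-\frac\sigma2}\big)^j\,2^{-\frac\sigma4j(j+1)} .
\end{equation}
In particular, $\|G_j(t)\|$ and $\|T_j(t)\|$ are at most $j!\,\eta_j$. The last
factor in \eqref{eta} comes from the growth of the thresholds, and it decays
faster than any power of $1/j!$. Thus, with $b_j=8(j+1)^2j!\,\eta_j$, we can
fix $\Lambda=\Lambda(M,\sigma)$ so large that
\begin{equation}\label{choice}
\sum_{j\geq1}b_j\leq\frac12,\qquad\text{and we set}\qquad
K=2\sum_{j\geq1}\lambda_jb_j<\infty .
\end{equation}

Since $w$ is bounded, \eqref{Hartree} has a unique global solution
$\phi\in C(\R;L^2)$. It has unit mass, and $v(t)=e^{-it\Delta}\phi(t)$ belongs
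to $C^1(\R;L^2)$. Let
\[
g_j(t)=\Tr\big(T_j(t)P_{v(t)}^{\otimes(j+1)}\big).
\]

\begin{proposition}\label{PROP:NF}
For $t\geq0$, we have
\begin{align}
\sum_{j\geq0}(U^*G_jU)(t)
&=\sum_{j\geq0}G_j(0)+\int_0^t\sum_{j\geq1}\lambda_j(U^*G_jU)(s)\,ds,
\label{NF1}\\
\sum_{j\geq0}g_j(t)
&=\sum_{j\geq0}g_j(0)+\int_0^t\sum_{j\geq1}\lambda_jg_j(s)\,ds .\label{NF2}
\end{align}
All the series converge absolutely in norm, uniformly in time.
\end{proposition}

\begin{proof}
The convergence follows from \eqref{eta} and \eqref{choice}. Let
$F_j=\frac iN\sum_e[w_e,G_{j-1}]$. A pair which does not meet the support of
$\ee$ contributes nothing to $\sum_e[w_e,G_\ee]$. Hence \eqref{homol} gives
$\dt G_j=\lambda_jG_j-F_j$ for $j\geq1$. By \eqref{Heis},
\[
\dt\sum_{j=0}^JU^*G_jU=\sum_{j=1}^J\lambda_jU^*G_jU+U^*F_{J+1}U .
\]
By \eqref{count} and \eqref{eta},
\[
\|F_{J+1}\|\leq2\|w\|_{L^\infty}(J+1)!\,\eta_J\longrightarrow0 .
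\]
We integrate in time and let $J\to\infty$ to obtain \eqref{NF1}. Note that
$\|w\|_{L^\infty}$ appears only in the term that vanishes.

The Hartree equation implies that
$\dt P_v=-i\Tr_2[w_{\{1,2\}}(t),P_v\otimes P_v]$, where $\Tr_2$ is the partial
trace over the second particle. Define
\[
f_j=\sum_{k=1}^j\Tr\big(i[w_{\{k,j+1\}},T_{j-1}\otimes1]\,
P_v^{\otimes(j+1)}\big).
\]
The product rule and \eqref{homol} give $\dt g_0=f_1$ and
$\dt g_j=\lambda_jg_j-f_j+f_{j+1}$ for $j\geq1$. Since $|f_{J+1}|$ obeys the
same bound as $\|F_{J+1}\|$, we obtain \eqref{NF2} in the same way.
\end{proof}

\section{Uniform estimates for bounded interactions}\label{SEC:4}

In this section, we prove Theorems \ref{THM:1} and \ref{THM:2} for bounded $w$,
with $K$ as in \eqref{choice}. Complex conjugation reverses time in both
\eqref{HN} and \eqref{Hartree}, so we only consider $t\geq0$. We begin with the
estimate which closes the normal form equation.

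\begin{lemma}\label{LEM:close}
Let $\Gamma$ be a symmetric state and let $P$ be a rank-one orthogonal
projection on $\HH$. Set $D=\|\gamma^{(1)}-P\|_1+\frac1N$. Then
\[
\|\gamma^{(k)}-P^{\otimes k}\|_1\leq6k^2D,\qquad1\leq k\leq N .
\]
\end{lemma}

\begin{proof}
If $k>N/2$, the right side exceeds $2$ and there is nothing to prove. Let
$k\leq N/2$. Write $\av X=\Tr(X\Gamma)$ and $Q=1-P$, and note that
\[
\alpha:=\av{Q_1}\leq\|\gamma^{(1)}-P\|_1 .
\]
Let $X$ be a self-adjoint operator on the first $k$ particles with
$\|X\|\leq1$. Let $\Pi=P_1\cdots P_k$ and $\Pi^\perp=1-\Pi$. Since
$\av{\Pi^\perp}\leq k\alpha$, we have
\begin{equation}\label{diag}
|\av{\Pi X\Pi}-\Tr(XP^{\otimes k})|+|\av{\Pi^\perp X\Pi^\perp}|\leq2k\alpha .
\end{equation}
To estimate $\av{\Pi X\Pi^\perp}$, we expand $1=\prod_{i\leq k}(P_i+Q_i)$ and
write
\[
\Pi^\perp=\sum_i\Pi_i+\sum_{i<l}\Pi_{il}.
\]
Here $\Pi_i=Q_i\prod_{m\neq i}P_m$, and the projection $\Pi_{il}$ collects the
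terms whose first two factors $Q$ are at the positions $i$ and $l$.

We have $\Pi X\Pi_i=Z_i\prod_{m\neq i}P_m$ for some operator $Z=ZQ$ on $\HH$
with $\|Z\|\leq1$. First,
\[
|\av{Z_i}|=|\Tr(Z(\gamma^{(1)}-P))|\leq D .
\]
Second, the projection $E=1-\prod_{m\neq i}P_m$ commutes with $Z_i$, so that
$|\av{Z_iE}|\leq\av E\leq(k-1)\alpha$. Hence
\begin{equation}\label{oneQ}
|\av{\Pi X\Pi_i}|\leq kD .
\end{equation}

Next, let $Y=\Pi X\Pi_{il}$, so that $Y=YQ_iQ_l$. For
$m\in\{l,k+1,\dots,N\}$, let $Y_m$ be obtained from $Y$ by replacing the
particle $l$ with $m$. Let $\overline Y$ be the average of these
$n=N-k+1\geq N/2$ operators. By symmetry,
$\av Y=\av{\overline Y}=\av{\overline YQ_i}$. For $m\neq m'$, the operator
$Y_m$ does not act on the particle $m'$, and thus
\[
Y_mY_{m'}^*=Y_mQ_mQ_{m'}Y_{m'}^*=Q_{m'}Y_mY_{m'}^*Q_m .
\]
It follows that $|\av{Y_mY_{m'}^*}|\leq\alpha$, and so
$\av{\overline Y\,\overline Y^*}\leq\alpha+\frac1n$. By the Cauchy-Schwarz
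inequality,
\begin{equation}\label{twoQ}
|\av Y|\leq\Big(\alpha+\frac1n\Big)^{\frac12}\alpha^{\frac12}\leq2D .
\end{equation}
Summing \eqref{oneQ} and \eqref{twoQ} gives
$|\av{\Pi X\Pi^\perp}|\leq2k^2D$. The adjoint term obeys the same bound. We add
\eqref{diag} and take the supremum over $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:1} for bounded $w$]
The state $\wt\Gamma(t)=U(t)\Gamma U(t)^*$ is symmetric. Its marginals
$\wt\gamma^{(k)}(t)$ differ from $\gamma^{(k)}(t)$ by the free evolution.
Therefore,
\[
D(t):=\|\gamma^{(1)}(t)-P_{\phi(t)}\|_1+\frac1N
=\|\wt\gamma^{(1)}(t)-P_{v(t)}\|_1+\frac1N .
\]
Let $\EE_j(t)=\Tr(G_j(t)\wt\Gamma(t))-g_j(t)$. By symmetry, the ordered trees
contribute $\tau_j\Tr(T_j\wt\gamma^{(j+1)})$ to $\Tr(G_j\wt\Gamma)$. (This term
is absent for $j\geq N$.) By \eqref{count} and \eqref{eta}, the remaining
graphs contribute at most $(1-\tau_j)j!\,\eta_j$ in absolute value. Also,
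$|g_j|\leq j!\,\eta_j$. Using \eqref{tau} and Lemma \ref{LEM:close}, we obtain
\begin{equation}\label{Ej}
|\EE_j(t)|\leq j!\,\eta_j\Big(\frac{2j^2}N+6(j+1)^2D(t)\Big)\leq b_jD(t),
\qquad j\geq1 .
\end{equation}

Take the expectation of \eqref{NF1} in the state $\Gamma$ and subtract
\eqref{NF2}:
\[
\EE_0(t)=\EE_0(0)+\sum_{j\geq1}\big(\EE_j(0)-\EE_j(t)\big)
+\int_0^t\sum_{j\geq1}\lambda_j\EE_j(s)\,ds .
\]
Here $\EE_0(t)=\Tr(A(\wt\gamma^{(1)}(t)-P_{v(t)}))$. We apply \eqref{Ej} and
\eqref{choice}, take the supremum over $A$, and add $1/N$ to both sides. This
gives
\begin{equation}\label{Gron}
D(t)\leq\frac32D(0)+\frac12D(t)+\frac K2\int_0^tD(s)\,ds .
\end{equation}
By Gronwall's inequality, $D(t)\leq3e^{Kt}D(0)$. A final application of Lemma
\ref{LEM:close} yields \eqref{rate}.
\end{proof}

For Theorem \ref{THM:2}, we replace Lemma \ref{LEM:close} with the following
averaging argument; see Nachtergaele-Scholz-Werner \cite{NSW}.

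\begin{lemma}\label{LEM:avg}
Let $S\subset\{1,\dots,N\}$, and let $X$ be a bounded operator on
$\HH^{\otimes N}$. Suppose that $\|[A_i,X]\|\leq c\|A\|$ for all $i\in S$ and
all bounded self-adjoint $A$ on $\HH$. Then
\[
\|[G,X]\|\leq4|S|c\|G\|
\]
for every bounded $G$ acting only on the particles in $S$.
\end{lemma}

\begin{proof}
Fix an orthonormal basis of $\HH$. Let $\mathcal U_n$ be the finite group of
signed permutations of the first $n$ basis vectors, extended by the identity.
Let $X_n$ be the average of $WXW^*$ over all $W=\prod_{i\in S}W^{(i)}_i$ with
$W^{(i)}\in\mathcal U_n$. A unitary is a sum $A+iA'$ with $A$ and $A'$
self-adjoint contractions, so $\|X_n-X\|\leq2|S|c$.

Let $X_\infty$ be a weak limit of a subsequence of $X_n$. It satisfies the same
bound and commutes with every $W$ as above, for every $n$. Only scalars commute
with $\bigcup_n\mathcal U_n$ on $\HH$. By the bicommutant theorem, $X_\infty$
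commutes with every operator acting on $S$. Hence $[G,X]=[G,X-X_\infty]$, and
the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:2} for bounded $w$]
Fix $l$ and $B$ with $\|B\|\leq1$, and let $X(t)=U(t)B_lU(t)^*$. Let $c(t)$ be
the supremum of $\|[A_i,X(t)]\|$ over $i\neq l$ and self-adjoint $A$ with
$\|A\|\leq1$. This function is bounded and lower semicontinuous, and $c(0)=0$.
Set $D(t)=c(t)+\frac1N$.

After relabeling, we may consider $i=1$ and $l\neq1$. The set $\CC_j$ is
invariant under permutations of $2,\dots,N$, and each support contains at most
$j$ of these labels. By \eqref{count}, at most $j\cdot j!\,N^{j-1}$ graphs have
$l$ in their support. For these we use $\|[G_\ee,X]\|\leq2\eta_j$, and for the
others we use Lemma \ref{LEM:avg}. We obtain
\[
\|[U^*G_jU,B_l]\|=\|[G_j,X]\|
\leq j!\,\eta_j\Big(\frac{2j}N+4(j+1)c\Big)\leq b_jD .
\]
Taking the commutator of \eqref{NF1} with $B_l$, we arrive again at
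\eqref{Gron}. Hence $c(t)\leq3e^{Kt}/N$.

Finally, $A_i(t)=U(t)^*A'_iU(t)$, where $A'=e^{-it\Delta}Ae^{it\Delta}$ has the
same norm as $A$. Splitting $A'$ into its real and imaginary parts proves the
theorem.
\end{proof}

\section{Singular interactions and general initial states}\label{SEC:5}

\subsection{Removal of the boundedness assumption}

Let $w$ be admissible. Let $\chi_\eps$ be an even non-negative mollifier
supported in $\{|x|\leq\eps\}$, and set $w^\eps=\chi_\eps*w_1+w_2$. Then
$w^\eps$ is bounded and admissible, with $\|w^\eps\|_*\leq\|w\|_*$. Let
$H_N^\eps$ and $\phi^\eps$ be the corresponding Hamiltonian and solution of
\eqref{Hartree}.

\begin{lemma}\label{LEM:approx}
\textup{(i)} For fixed $N$ and $t$, we have $e^{-itH_N^\eps}\to e^{-itH_N}$
strongly as $\eps\to0$.

\noindent\textup{(ii)} The equation \eqref{Hartree} has a unique solution in
$C(\R;L^2)\cap L^q_{\rm loc}(\R;L^r)$. It conserves mass and depends
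continuously on $\phi_0$. Moreover, $\phi^\eps(t)\to\phi(t)$ in $L^2$ for each
$t$.
\end{lemma}

\begin{proof}
(i) By the H\"older and Gagliardo-Nirenberg inequalities,
\[
\int|f|^2|w_1|\lesssim\|w_1\|_{L^p}\|f\|_{L^2}^{2\sigma}\|f\|_{H^1}^{2-2\sigma},
\qquad f\in H^1(\Omega).
\]
We apply this in the variable $x_i$, with the other variables frozen. It shows
that the interaction is infinitesimally form bounded with respect to $H^0$,
uniformly in $\eps$. Moreover,
\[
\Big|\int|f|^2(w-w^\eps)\Big|\leq o(1)\|f\|_{H^1}^2
\]
uniformly in $f$. For $w_1\in L^p$, this holds because $\chi_\eps*w_1\to w_1$
in $L^p$. For a measure in one dimension, it holds because the
$C^{1/2}$-norm of $|f|^2$ is $O(\|f\|^2_{H^1})$. Thus the forms converge in
norm on $H^1(\Omega^N)$. This implies norm resolvent convergence, and hence
strong convergence of the groups \cite[Theorems VIII.25 and VIII.21]{ReSi}.

(ii) For $T\leq1$, let $X_T=C([0,T];L^2)\cap L^q([0,T];L^r)$. The free
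evolution maps $L^2$ into $X_T$. For some $\kappa>0$, we have
\begin{equation}\label{tri}
\begin{split}
\Big\|\int_0^te^{i(t-s)\Delta}\big[(w_1*\varrho)f\big]ds\Big\|_{X_T}
&\lesssim T^\kappa\|w_1\|_{L^p}\|\varrho\|_{L^{q/2}_TL^{r/2}}\|f\|_{X_T},\\
\Big\|\int_0^te^{i(t-s)\Delta}\big[(w_2*\varrho)f\big]ds\Big\|_{X_T}
&\lesssim T\|w_2\|_{L^\infty}\|\varrho\|_{L^\infty_TL^1}\|f\|_{X_T}.
\end{split}
\end{equation}
On $\R^d$, these follow from the Strichartz estimates and the Young and
H\"older inequalities, with $\kappa=1-\frac4q=\sigma$. On $\T$, we use
Bourgain's estimate \cite{BO}
\[
\|e^{it\partial_x^2}f\|_{L^4([0,T]\times\T)}\lesssim T^{\frac18}\|f\|_{L^2},
\]
which is also a consequence of \eqref{squares}. By duality and the
Christ-Kiselev lemma \cite{CK}, the Duhamel operator maps $L^{4/3}_{t,x}$ into
$X_T$ with norm $O(T^{\frac18})$. This gives \eqref{tri} with $\kappa=\frac18$.

Take $\varrho=f_1\overline{f_2}$ in \eqref{tri}. The contraction principle
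gives local existence, uniqueness, and continuous dependence in $X_T$, for both
$w$ and $w^\eps$. The time $T$ depends only on $\|w\|_*$ and the size of the
data. Since $w^\eps*\varrho-w*\varrho=w_1*(\chi_\eps*\varrho-\varrho)$, the
same estimates give
\[
\|\phi^\eps-\phi\|_{X_T}\lesssim\|\phi^\eps(0)-\phi(0)\|_{L^2}
+\big\|\chi_\eps*|\phi|^2-|\phi|^2\big\|_{L^{q/2}_TL^{r/2}} .
\]
The last term tends to $0$. Each $\phi^\eps$ conserves mass, and hence so does
$\phi$. We can therefore iterate with a fixed time step, in both time
directions.
\end{proof}

By Section \ref{SEC:4}, Theorems \ref{THM:1} and \ref{THM:2} hold for $w^\eps$
with a constant $K$ independent of $\eps$. By Lemma \ref{LEM:approx}, the
evolved states converge in trace norm, and the operators $A_i(t)$ converge
strongly. Letting $\eps\to0$ proves both theorems in general. Corollary
\ref{COR:LL} is the case $w=g\delta_0$, $\Gamma=P_{\phi_0}^{\otimes N}$.

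\subsection{Proof of Theorem \ref{THM:3}}

We measure a bounded number of particles and condition on the outcome, as is
done in proofs of quantum de Finetti theorems; see, for example, \cite{BH}.
Theorem \ref{THM:2} shows that the measurement has a negligible effect, and
Theorem \ref{THM:1} applies to the conditioned states.

Assume that $\|A^s\|\leq1$. Let $O_N=\ft{A^1}(t_1)\cdots\ft{A^\nu}(t_\nu)$, and
let $F(u)$ be the integrand in \eqref{corr}. Implicit constants may depend on
$K$, $\nu$, and the times $t_s$.

\medskip
\noindent\emph{Step 1: states near one condensate.} We claim that every state
$\Gamma$ and every unit vector $u$ satisfy
\begin{equation}\label{near}
|\Tr(\Gamma O_N)-F(u)|
\lesssim\Big(\Tr(\Gamma\ft{Q_u})+\frac1N\Big)^{\frac14}.
\end{equation}
Both $O_N$ and $\ft{Q_u}$ commute with permutations. After averaging, we may
thus assume that $\Gamma$ is symmetric. Let $\alpha=\Tr(\Gamma\ft{Q_u})$.
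Decomposing $\gamma^{(1)}(0)$ into blocks with respect to $P_u$ and $Q_u$ gives
$\|\gamma^{(1)}(0)-P_u\|_1\leq4\alpha^{\frac12}$.

Let $a_s=\av{\phi_u(t_s),A^s\phi_u(t_s)}$ and $Y_s=\ft{A^s}(t_s)-a_s$. We
expand $Y_s^*Y_s$ as a double sum over the particles and separate the diagonal.
By Theorem \ref{THM:1},
\[
\Tr(\Gamma Y_s^*Y_s)
\leq\frac4N+4\big\|\gamma^{(2)}(t_s)-P_{\phi_u(t_s)}^{\otimes2}\big\|_1
\lesssim\alpha^{\frac12}+\frac1N .
\]
Now \eqref{near} follows from the Cauchy-Schwarz inequality and the identity
\[
O_N-F(u)=\sum_{s=1}^\nu\ft{A^1}(t_1)\cdots\ft{A^{s-1}}(t_{s-1})\,Y_s\,
a_{s+1}\cdots a_\nu .
\]
Put $\rho(u,u')=\Tr(P_uQ_{u'})=1-|\av{u,u'}|^2$. Apply \eqref{near} to
$\Gamma=P_u^{\otimes N}$, once with $u$ and once with $u'$, and let
$N\to\infty$. This gives
\begin{equation}\label{Holder}
|F(u)-F(u')|\lesssim\rho(u,u')^{\frac14}.
\end{equation}

\medskip
\noindent\emph{Step 2: the measurement.} Fix $\eps>0$. By separability and
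dominated convergence, there are unit vectors $u_1,\dots,u_n$ such that
\[
\int\min_a\rho(u,u_a)\,d\mu(u)\leq\eps .
\]
Choose an integer $L$ with $2nL^{-\frac12}\leq\eps$, and divide the first
$m=nL$ particles into $n$ groups of size $L$. Let $f_a$ be the average of
$(Q_{u_a})_i$ over the $a$th group. The operators $f_1,\dots,f_n$ commute. Let
$E_a$ be their joint spectral projection onto the event that $a$ is the first
index minimizing $f_a$. Then $\sum_aE_a=1$.

In the state $P_u^{\otimes m}$, the observable $f_b$ has mean $\rho(u,u_b)$ and
variance at most $1/L$. On the event that $a$ is selected,
\[
\rho(u,u_a)\leq\min_b\rho(u,u_b)+2\sum_b|f_b-\rho(u,u_b)| .
\]
Taking expectations and integrating in $u$, we obtain
\begin{equation}\label{estim}
\int\sum_a\Tr(E_aP_u^{\otimes m})\,\rho(u,u_a)\,d\mu(u)\leq2\eps .
\end{equation}

\medskip
\noindent\emph{Step 3: conclusion.} We let $N\to\infty$ with $n$ and $m$ fixed.
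By Theorem \ref{THM:2}, $\|[O_N,B_l]\|\lesssim\|B\|/N$ for every $l$ and $B$.
Lemma \ref{LEM:avg} then gives $\|[O_N,E_a]\|\lesssim m/N$, and hence
\[
\Tr(\Gamma_NO_N)=\sum_a\Tr(E_a\Gamma_NE_aO_N)+o(1).
\]
Let $\pi_a=\Tr(\Gamma_NE_a)$. For each $a$ with $\pi_a>0$, apply \eqref{near}
to the state $\pi_a^{-1}E_a\Gamma_NE_a$ and the vector $u_a$. By Jensen's
inequality and the symmetry of $\Gamma_N$,
\[
\Big|\Tr(\Gamma_NO_N)-\sum_a\pi_aF(u_a)\Big|
\lesssim\Big(\sum_a\Tr\big(\gamma_N^{(m+1)}(0)\,E_a\otimes Q_{u_a}\big)
+\frac{m+1}N\Big)^{\frac14}+o(1).
\]
By hypothesis, the sum on the right converges to the left side of
\eqref{estim}. Moreover,
\[
\sum_a\pi_aF(u_a)\longrightarrow
\int\sum_a\Tr(E_aP_u^{\otimes m})F(u_a)\,d\mu(u)
=\int F\,d\mu+O(\eps^{\frac14})
\]
by \eqref{Holder}, \eqref{estim}, and Jensen's inequality. Since $\eps$ is
arbitrary, this proves \eqref{corr}.

Finally, take $\nu=k$ and $t_1=\dots=t_k=t$. The trace in \eqref{corr} then
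equals $\Tr(\gamma_N^{(k)}(t)A^1\otimes\dots\otimes A^k)+O(k^2/N)$. Choosing
the $A^s$ of rank one, we see that $\gamma_N^{(k)}(t)$ converges weakly to
$\int P_{\phi_u(t)}^{\otimes k}d\mu(u)$. These operators and their limit are
non-negative with trace one, so the convergence holds in trace norm. \qed

\end{document}
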